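\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SC}{\mathcal{SC}}
\newcommand{\ub}{\underline{\mathbf{b}}}
\newcommand{\eps}{\varepsilon}

\title[Polytopality of spherical subword complexes]{The Coxeter groups whose spherical subword complexes are all polytopal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that all spherical subword complexes of a Coxeter group, finite or not, are polytopal if and only if the group has no standard parabolic subgroup of type $A_3$, $B_3$ or $H_3$. In the absence of types $B_3$ and $H_3$, we also settle the question for each Demazure product separately. For instance, all spherical subword complexes of a permutation are polytopal if and only if it avoids the pattern $4321$. The polytopes are defined by linear equations which couple dual cyclic polytopes, and require no hypothesis on root configurations.

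\medskip\noindent
{\sc keywords.} Subword complexes, Coxeter groups, polytopal spheres, Gale transforms
\end{abstract}

\maketitle

\section*{Introduction}

A.~Knutson and E.~Miller associated a simplicial sphere to every word in the generators of a Coxeter group, and asked whether these spherical subword complexes are boundary complexes of convex polytopes~\cite[Question~6.4]{KM}. The family contains the cluster complexes and the multi-cluster complexes of C.~Ceballos, J.-P.~Labb\'e and C.~Stump~\cite{CLS}. In rank two, the latter are realized by cyclic polytopes.

For finite groups, V.~Pilaud and C.~Stump proved that every root independent subword complex is realized by the polar of its brick polytope~\cite{PS}. L.~Bossinger, M.~Gorsky and J.~Simental extended polytopality to double root free subword complexes of finite Weyl groups~\cite{BGS}, and Z.~Li to those of arbitrary Coxeter groups~\cite{Li}. In these results, the dimension of the polytope is at most the length of the Demazure product. Beyond them, N.~Bergeron, C.~Ceballos and J.-P.~Labb\'e found fan realizations in type $A_3$~\cite{BCL}, and L.~Crespo Ruiz and F.~Santos realized some small multiassociahedra as polytopes~\cite{CS}.

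\medskip

In this paper, we determine the groups for which polytopality holds with no hypothesis on the word. This requires
\begin{itemize}
\item a construction of polytopes for words of arbitrary length, whenever there is no finite irreducible parabolic subgroup of rank three, and
\item a non-polytopal subword complex in each of the types $A_3$, $B_3$ and $H_3$.
\end{itemize}
The construction also applies to many elements of groups containing $A_3$, and it is optimal for all simply laced groups.

\section{Main results}

We collect the statements here. Sections~\ref{sec:blocks} and~\ref{sec:polytopes} contain the construction. Sections~\ref{sec:indices} and~\ref{sec:obstructions} contain the obstructions and can be read independently.

\subsection{Main definitions}

Let $(W,S)$ be a Coxeter system, and let $Q$ be a word on $S$ with Demazure product $\delta(Q)$. The faces of the \emph{spherical subword complex} $\SC(Q)$ are the sets of positions of $Q$ whose complement contains a reduced word for $\delta(Q)$. We call $\SC(Q)$ \emph{polytopal} if it is isomorphic to the boundary complex of a simplicial polytope.

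If $J\subseteq S$ generates a finite group $W_J$, we write $w_J$ for its longest element. An element $\rho\in W$ is \emph{$A_3$-free} if no reduced word for $\rho$ has a factor (of consecutive letters) which is a reduced word for some $w_J$ with $J$ of type $A_3$.

\subsection{Realizations and obstructions}

\begin{theorem}\label{thm:positive}
Assume that $W$ has no standard parabolic subgroup of type $B_3$ or $H_3$. If $\delta(Q)$ is $A_3$-free, then $\SC(Q)$ is polytopal.
\end{theorem}

\begin{theorem}\label{thm:negative}
If $W$ is of type $A_3$, $B_3$ or $H_3$ and $S=\{a,b,c\}$, then $\SC((abc)^k)$ is not polytopal for $k$ large enough.
\end{theorem}

\subsection{The classification}

\begin{theorem}\label{thm:main}
Let $(W,S)$ be any Coxeter system.
\begin{enumerate}[(1)]
\item All spherical subword complexes of $W$ are polytopal if and only if $W$ has no standard parabolic subgroup of type $A_3$, $B_3$ or $H_3$.
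\item If $W$ has none of type $B_3$ or $H_3$, and $\rho\in W$, then $\SC(Q)$ is polytopal for all $Q$ with $\delta(Q)=\rho$ if and only if $\rho$ is $A_3$-free.
\end{enumerate}
\end{theorem}

The finite groups satisfying (1) are the products of groups of rank at most two. The irreducible affine ones are $\tilde A_1$, $\tilde A_2$, $\tilde C_2$ and $\tilde G_2$. Every infinite group of rank three also satisfies it.

\begin{corollary}\label{cor:perm}
For a permutation $\rho$, the complex $\SC(Q)$ is polytopal for all $Q$ with $\delta(Q)=\rho$ if and only if $\rho$ avoids $4321$.
\end{corollary}

\begin{corollary}\label{cor:multi}
There is an absolute constant $k_0$ such that, for $k\ge k_0$, the $k$-th multi-cluster complex of a finite irreducible Coxeter group is polytopal if and only if the rank is at most two.
\end{corollary}

\section{Background on Coxeter groups and subword complexes}

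\subsection{Coxeter groups}

We refer to~\cite{BB} for standard facts. Let $m_{st}$ be the order of $st$. Two generators are \emph{adjacent} if $m_{st}\ge3$. Two subsets of $S$ are \emph{orthogonal}, written $J\perp K$, if they are disjoint and commute. We write $c\perp J$ if $c$ is a product of generators orthogonal to $J$. The Demazure product of two elements is denoted by $x*y$.

We use the geometric representation, with $\langle\alpha_s,\alpha_t\rangle=-\cos(\pi/m_{st})$. An element $x$ \emph{inverts} a positive root $\gamma$ if $x(\gamma)$ is negative. The set $D(x)$ of right \emph{descents} consists of the $s$ such that $x$ inverts $\alpha_s$, and it generates a finite group. We say that $x$ \emph{ends with} $u$ if $\ell(xu^{-1})=\ell(x)-\ell(u)$. If $c\perp J$, then $x$ and $xc$ invert the same roots of $W_J$, so they end with the same elements of $W_J$.

\begin{lemma}\label{lem:roots}
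Let $x\in W$.
\begin{enumerate}[(1)]
\item Any two roots inverted by $x$ have scalar product greater than $-1$.
\item If $p$ is adjacent to $s$, and $x$ inverts a root with coefficient at least $2$ on $\alpha_s$ and $0$ on $\alpha_p$, then $p\notin D(x)$.
\item Let $6\le m_{st}<\infty$. If $x$ ends with $sts$, it inverts a root of $W_{\{s,t\}}$ with coefficient at least $2$ on $\alpha_s$. If $x$ ends with $tsts$, the same holds for $\alpha_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Two positive roots with scalar product at most $-1$ have infinitely many roots in their cone. This gives (1), which implies (2). For (3), take $st(\alpha_s)$ and $sts(\alpha_t)$. In both cases the coefficient is $4\cos^2(\pi/m_{st})-1\ge2$.
\end{proof}

\subsection{Subword complexes}

By~\cite[Corollary~3.8]{KM}, $\SC(Q)$ is a sphere of dimension $|Q|-\ell(\delta(Q))-1$. It therefore contains no other sphere of this dimension.

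\begin{lemma}\label{lem:basic}
Let $\rho=\delta(Q)$ and $N=\ell(\rho)$.
\begin{enumerate}[(1)]
\item If $Q$ is, up to commutations, a subword of $Q'$, if $\delta(Q')=\rho$, and if $\SC(Q')$ is polytopal, then $\SC(Q)$ is polytopal.
\item If $u,v$ are reduced words and $\ell(u\rho v)=\ell(u)+N+\ell(v)$, then $\SC(uQv)\cong\SC(Q)$.
\item Let $P\subseteq\R_{\ge0}^{|Q|}$ be a nonempty polytope cut out by $N$ affine equations. If the support of every point of $P$ contains a reduced word for $\rho$, then the polar of $P$ realizes $\SC(Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $\SC(Q)$ is the link of a face of $\SC(Q')$. In (2), one sphere contains the other and they have the same dimension. In (3), the support of a vertex has at most $N$ elements, so it is a reduced word for $\rho$. Hence $P$ is simple of dimension $|Q|-N$, and the boundary of its polar is a subsphere of $\SC(Q)$ of full dimension.
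\end{proof}

\section{Block decompositions}\label{sec:blocks}

In Sections~\ref{sec:blocks} and~\ref{sec:polytopes}, $W$ has no standard parabolic subgroup of type $B_3$ or $H_3$, and $\rho=\delta(Q)$ is $A_3$-free. We call $x$ \emph{admissible} if $x\le\rho$ in right weak order. A \emph{block} is a singleton $\{s\}\subseteq S$ or a \emph{pair}, by which we mean a set $\{s,t\}$ with $3\le m_{st}<\infty$. The hypotheses have two consequences, which we use constantly:
\begin{itemize}
\item if $x$ is admissible, the connected components of $D(x)$ are blocks;
\item if $r$ and $t$ are distinct, commute, and are adjacent to $s$, and if $m_{rs}=3$, then $m_{st}=3$ or $m_{st}\ge6$.
\end{itemize}

\subsection{Tight sequences}

For a sequence of blocks $J_1,\dots,J_n$, set $x_i=w_{J_1}*\dots*w_{J_i}$. A \emph{swap} exchanges two consecutive orthogonal blocks.

\begin{definition}
The sequence is \emph{tight} if $x_n$ is admissible and, after any swaps,
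\begin{itemize}
\item[(T1)] no block contains a neighboring block, and
\item[(T2)] no singleton can be enlarged to a pair without changing $x_n$.
\end{itemize}
\end{definition}

Initial segments of a tight sequence are tight.

\begin{lemma}\label{lem:cover}
Up to commutations, $Q=Q_1\cdots Q_n$, where $Q_i$ is a word on $J_i$ and $J_1,\dots,J_n$ is a tight sequence with $x_n=\rho$.
\end{lemma}

\begin{proof}
Without tightness, the letters of $Q$ provide such a decomposition. Choose one with $n$ minimal, and then with $\sum|J_i|$ maximal.
\end{proof}

\begin{lemma}\label{lem:source}
Let $J_1,\dots,J_n$ be tight.
\begin{enumerate}[(1)]
\item The block $J_n$ is a connected component of $D(x_n)$.
\item Each $s\in D(x_n)$ lies in a block followed only by blocks orthogonal to $s$. We call it the \emph{source} of $s$. Adjacent descents have the same source.
\item We have $J_n\not\subseteq D(x_{n-1})$. If $s\in J_n\cap D(x_{n-1})$, then $J_n$ and the source of $s$ in $J_1,\dots,J_{n-1}$ are both pairs.
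\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $J_n\subseteq D(x_n)$, and (T2) gives (1). So a descent outside $J_n$ is orthogonal to $J_n$ and belongs to $D(x_{n-1})$. By induction, sources exist. If adjacent descents had different sources, the later source would not be orthogonal to the other descent. Finally, if $J_n\subseteq D(x_{n-1})$, or if the source of $s$ is $\{s\}$, then swaps make $J_n$ and this source consecutive, contradicting (T1).
\end{proof}

Let $y_i$ be the longest element of $W_{J_i}$ with which $x_{i-1}$ ends. It is unaffected by swaps, and
\begin{equation}\label{eq:product}
x_n=\prod_{i=1}^n y_i^{-1}w_{J_i},\qquad \ell(x_n)=\sum_{i=1}^n\big(\ell(w_{J_i})-\ell(y_i)\big).
\end{equation}

\subsection{Overlaps between blocks}

The next lemma forces the $y_i$ to be short.

\begin{lemma}\label{lem:two}
Let $K=\{r,s\}$ and $J=\{s,t\}$ be pairs. Let $x=zc$ be admissible, with $K\subseteq D(z)$, $c\perp s$ and $\ell(x)=\ell(z)+\ell(c)$. Assume that $x$ ends with $ts$. If $m_{st}=3$, assume also that $x*w_J$ is admissible. Then $c\perp t$, and either
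\begin{enumerate}[(i)]
\item $r=t$, so that $J\subseteq D(x)$, or
\item $m_{rs}=3$, $m_{rt}=2$, $m_{st}\ge6$, $z$ ends with $w_Jrs$, and $x$ does not end with $sts$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show, without the assumption on $x*w_J$:
\begin{itemize}
\item[$(*)$] if $z$ ends with $ts$ and $r\ne t$, then $m_{rs}=3$, $m_{rt}=2$, and $z$ ends with $w_Jrs$.
\end{itemize}
Indeed, $zs$ inverts $\alpha_t$ and all positive roots of $W_K$ except $\alpha_s$. We apply Lemma~\ref{lem:roots}. If $r$ were adjacent to $t$, we would have $\langle r(\alpha_s),\alpha_t\rangle\le-1$. If $m_{rs},m_{st}\ge4$, we would have $\langle s(\alpha_r),\alpha_t\rangle\le-1$. The case $m_{rs}\ge6$ is excluded by parts (2) and (3). Hence $m_{rt}=2$ and $m_{rs}=3$. Then $zsr$ has descents $s$ and $t$, which proves $(*)$.

We now use induction on $\ell(x)$. Suppose that $c=e$ and $r\ne t$. If $m_{st}=3$, then $x*w_J$ ends with $w_Jrst$, the longest element of type $A_3$, which is impossible. So $m_{st}\ge6$. As $r\in D(x)$, Lemma~\ref{lem:roots} shows that $x$ does not end with $sts$.

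Suppose next that $c=c'p$ with $p\in S$ and $\ell(c')<\ell(c)$, and let $x'=zc'$. If $p\perp t$, apply the induction hypothesis to $x'$. Otherwise $p$ is adjacent to $t$, and we derive a contradiction. The element $xs$ has descents $p$ and $t$. Thus $x's=xsp$ ends with exactly $m_{pt}-1$ alternating letters of $\{p,t\}$, the last being $t$, and $x's*w_{\{p,t\}}=xs$ is admissible. Neither (i) nor (ii) allows such an ending. By induction, there is no length-additive factorization $x's=z_1c_1$ in which $c_1\perp t$ and $D(z_1)$ contains a pair containing $t$.

Now $x's=(zs)c'$. If a reduced word for $c'$ had a letter adjacent to $t$, cutting after the last such letter would give a forbidden factorization. Hence $c'\perp J$ and $z$ ends with $ts$. If $r\ne t$, then $(*)$ gives the forbidden factorization $(zsr)(rc')$. Hence $r=t$ and $J\subseteq D(x')$.

It follows that $x'st$ ends with $m_{st}-2$ alternating letters of $J$, the last being $s$, and also with $m_{pt}-2$ alternating letters of $\{p,t\}$, the last being $p$. By Lemma~\ref{lem:roots}(2) and (3), both $m_{st}$ and $m_{pt}$ are less than $6$. They are not both at least $4$, since $x'st$ would then invert two roots with
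\[
\langle s(\alpha_t),p(\alpha_t)\rangle=1-2\cos^2(\pi/m_{st})-2\cos^2(\pi/m_{pt})\le-1 .
\]
So both equal $3$, and $x$ ends with $pw_Jp$. Then $x*w_J$ ends with $pw_Jpt$, the longest element of type $A_3$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:single}
Consider a tight sequence and a pair $J=\{s,t\}\not\subseteq D(x_n)$. The source of $s$ is a singleton in each of the following cases:
\begin{itemize}
\item $m_{st}\ge6$ and $x_n$ ends with $sts$;
\item $m_{st}<6$, $x_n$ ends with $ts$, and $x_n*w_J$ is admissible.
\end{itemize}
Consequently $\ell(y_i)\le2$ for all $i$, with equality only if $\ell(w_{J_i})\ge6$.
\end{corollary}

\begin{proof}
If the source is a pair $J_h$, apply Lemma~\ref{lem:two} with $z=x_h$. The last statement follows from Lemma~\ref{lem:source}(3).
\end{proof}

\subsection{Zigzags}

We now describe how an overlap of length two can arise.

\begin{lemma}\label{lem:zigzag}
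Let $K=\{r,s\}$ and $J=\{s,t\}$ be pairs with $m_{rs}=3$, $m_{rt}=2$ and $m=m_{st}\ge6$. If a tight sequence ends with $K$, and $x_n$ ends with $ts$, then after swaps the sequence ends with
\[
J,\ K,\ \big(\{t\},K,\{t\},K\big)^j
\]
for some $j\ge0$. Moreover $j=0$ unless $m=6$.
\end{lemma}

\begin{proof}
We use induction on $n$. Write $x_n=vw_K$. By Lemma~\ref{lem:two}, $vs=x_nsr$ ends with $w_J$. So $v$ ends with exactly $m-1$ alternating letters of $J$, the last being $t$. We have $x_{n-1}=vy_n$ with $y_n\in\{e,r,s\}$.

If $y_n=s$, the descents $s,t$ of $x_{n-1}$ have source $J$. We move it to position $n-1$ and are done. If $y_n=e$, the source of $t$ is $\{t\}$ by Corollary~\ref{cor:single}. Move it to position $n-1$ and enlarge it to $J$. This replaces $x_{n-1}$ by $vs$ and leaves $x_n$ unchanged, contradicting (T2).

Assume now that $y_n=r$, and let $T=\{r,s,t\}$. Both $v$ and $vt$ end with four alternating letters of $J$. For a root $\gamma$ of $W_J$, the root $r(\gamma)$ has equal coefficients on $\alpha_r$ and $\alpha_s$. Hence, for each generator in $T$, both $vr$ and $vtr$ invert a root of $W_T$ in which the corresponding coefficient is at least $2$.

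Let $J_l$ be the last block before $J_n$ which is not orthogonal to $T$. Then $x_l$ inverts the same roots of $W_T$ as $x_{n-1}=vr$. By Lemma~\ref{lem:roots}(2), $J_l\subseteq T$, so $J_l$ is $\{r\}$ or $\{t\}$. Move it to position $n-1$. By (T1) it is $\{t\}$, and $x_{n-2}=vtr$. In the same way, we may assume that $J_{n-2}\subseteq T$. This block is a component of $D(vtr)$, which contains $r$ but not $t$, and it is not $\{r\}$ by (T1). So $J_{n-2}=K$.

Write $x_{n-2}=v'w_K$, so that $v=v'rst$, and set $z=v'rt=vtst$. The element $z$ is admissible, has descents $r,s$, and ends with $m-4$ alternating letters of $J$. By Lemma~\ref{lem:two}, $m=6$ and $z$ ends with $w_Jrs=tstst\,rsr$. Therefore $v'=zrt$ ends with $tstst\,rst$, and in particular with $tst$. There are three possibilities for $x_{n-3}$.

\emph{Case $x_{n-3}=v's$.} The source of $s$ is a pair and $v's$ ends with $sts$, so $t\in D(v's)$ by Corollary~\ref{cor:single}. Also $t\in D(vs)$. Thus $v'$ inverts
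\[
s(\alpha_t)=\sqrt3\alpha_s+\alpha_t\qquad\text{and}\qquad rsts(\alpha_t)=\sqrt3\alpha_r+\sqrt3\alpha_s+2\alpha_t .
\]
Their scalar product is $-1$, which is impossible.

\emph{Case $x_{n-3}=v'$.} By Corollary~\ref{cor:single}, we may assume that $J_{n-3}=\{t\}$. Then $x_{n-4}=zr$ ends with $rs$, and $zr*w_K=z$ is admissible. By the same corollary, we may assume that $J_{n-4}=\{s\}$. Enlarging this block to $K$ replaces $x_{n-3}$ by $zt=v'r$ and leaves $x_{n-2}$ unchanged, contradicting (T2).

\emph{Case $x_{n-3}=v'r=zt$.} This element ends with $tst$ and has descents $r,t$, hence not $s$. By Corollary~\ref{cor:single}, we may assume that $J_{n-3}=\{t\}$. Then $x_{n-4}=z$, whose descents $r,s$ have source $K$. Move this source to position $n-4$ and apply the induction hypothesis.
\end{proof}

Suppose that $y_i=ts$, and let $J=J_i=\{s,t\}$. By Lemma~\ref{lem:two}, the source of $s$ is a pair $K$ as in Lemma~\ref{lem:zigzag}. The blocks between this source and $J_i$ are orthogonal to $J$, because each factor $y_l^{-1}w_{J_l}$ involves all generators of $J_l$ by Corollary~\ref{cor:single}. After swaps, $J_i$ is therefore the last of a run of consecutive blocks
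\[
J,\ K,\ \big(\{t\},K,\{t\},K\big)^j,\ J .
\]
We call this run a \emph{zigzag}. Its first $K$ has $y=s$, and its other blocks $K$ have $y=r$.

\subsection{Strands}

Fix a tight sequence with $x_n=\rho$. If $y_i\ne e$, let $s$ be its last letter, and draw a \emph{short strand} labeled $s$ from the source of $s$ in $J_1,\dots,J_{i-1}$ to $J_i$. If $y_i=ts$, draw also a \emph{long strand} labeled $t$ from the first block of its zigzag to $J_i$.

At most one short strand leaves each block. Indeed, if two of them ended at $i<i'$, the label of the second would be orthogonal to $J_i$, although it is equal or adjacent to the label of the first. So the short strands form disjoint paths. The pairs of a zigzag form a subpath joining two successive pairs with $m\ge6$ on such a path. In particular, different zigzags share no strand.

We attach \emph{virtual letters} to $J_i$, one for each end of a strand at $J_i$. On the left, they form the word $y_i$. On the right, they form the word $y_i'$ of outgoing labels, the short one first. On both sides the short label is thus the inner one.

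\begin{proposition}\label{prop:glue}
Let $X_i$ be a word on $J_i$, and let $Z_i$ be a subword of $y_iX_iy_i'$ which is a reduced word for $w_{J_i}$. If the $Z_i$ use no strand at both ends, then $X_1\cdots X_n$ contains a reduced word for $\rho$.
\end{proposition}

\begin{proof}
Suppose that a strand ending at $J_i$ is used at neither end, and insert its letter of $y_i$ in $Z_i$. Either the word is still alternating and we delete its last letter, or the new letter equals the next one and we delete the latter. The deleted letter is not in $y_i$. So the unused strand disappears, or is replaced by one ending further right. Repeating this, we may assume that each strand is used at exactly one end. By~\eqref{eq:product}, the $Z_i$ then use exactly $\ell(\rho)$ letters of the $X_i$.

For any choice of one end of each strand, let $l_i$ and $l_i'$ be the products of the chosen letters of $y_i$ and $y_i'$. It remains to see that $\prod_i l_i^{-1}w_{J_i}l_i'^{-1}=\rho$. When all right ends are chosen, this is~\eqref{eq:product}. Changing the end of a short strand moves its label across blocks orthogonal to it. Changing the end of a long strand, after swaps and with right ends chosen for all short strands, moves $t$ across
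\[
rs\,(tsr\,tsr)^j\,s=r\,(ststs\,r)^j .
\]
This element commutes with $t$, since $j=0$ or $m_{st}=6$.
\end{proof}

\section{Polytopal realizations}\label{sec:polytopes}

Write $Q=Q_1\cdots Q_n$ as in Lemma~\ref{lem:cover}, and set $m_i=\ell(w_{J_i})$. By Lemma~\ref{lem:basic}(1), we may lengthen each $Q_i$ so that it contains a reduced word for $w_{J_i}$.

We rely on the classical fact behind cyclic polytopes: a nonzero finitely supported signed measure on $\R$ which annihilates all polynomials of degree at most $m-2$ has $m$ atoms of alternating signs.

\subsection{The equations}

A \emph{node} is the set of strands of a zigzag, or a single short strand lying in no zigzag. A \emph{port} consists of a block and a node having a strand with an end at this block. Blocks and nodes are the vertices of a forest $\Gamma$ whose edges are the ports.

We take a variable $\lambda_j\ge0$ for each position $j$ of $Q$, a real variable $f$ for each node, and a real variable $g$ for each port with two strand ends. Let $h_i=\sum_{j\in Q_i}\lambda_j$.

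For each pair $J_i$, choose a bijection $\sigma:J_i\to\{\pm1\}$, and place the positions of $Q_i$ in increasing order in the interval $(0,1)$. The \emph{inner} and \emph{outer} points are $-1$ and $-2$ on the left, and $2$ and $3$ on the right. We define a signed measure $\nu_i$. A position $j$ with letter $p$ has mass $\sigma(p)\lambda_j$. Given $\eps>0$, each port at $J_i$ contributes \emph{virtual masses}, and defines a linear form $L$ for each of its ends, as follows.
\begin{itemize}
\item[(P1)] \emph{One end, with label $p$.} Put mass $\sigma(p)\eps^2f$ at the inner point on its side, and set $L=h_i$.
\item[(P2)] \emph{A short end with label $p$ and a long end with label $q$.} On their side, put mass $\sigma(q)g$ at the inner point and $\sigma(q)\eps^2f$ at the outer point. Set $L=h_i+g/\eps$ for the short end and $L=h_i-g/\eps$ for the long end.
\item[(P3)] \emph{A block $K$ inside a zigzag, with left label $p$ and right label $p'$.} Write $K=\{p,q\}$. Set $L=h_i+g/\eps$ for the left end and $L=h_i-g/\eps$ for the right end. Put masses on the left only: those of (P2) if $p'=p$, and that of (P1) if $p'=q$.
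\end{itemize}

\begin{definition}
Let $P_\eps$ be the set of $\lambda\ge0$ for which there are $f$'s and $g$'s such that
\begin{itemize}
\item[(E1)] $\int\tau^k\,d\nu_i(\tau)=0$ for each pair $J_i$ and $0\le k\le m_i-2$;
\item[(E2)] $L+L'=2f$ for each strand, where $L,L'$ are the forms of its two ends and $f$ is the variable of its node;
\item[(E3)] the $h_i$ have average $1$ over the blocks of each component of $\Gamma$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:count}
For small $\eps$, the set $P_\eps$ is a nonempty polytope cut out by $\ell(\rho)$ affine equations. On $P_\eps$, all $h_i$ and all $f$ are positive, and the virtual masses of $\nu_i$ are at most $Ch_i$ in absolute value, with $C$ independent of $\eps$.
\end{lemma}

\begin{proof}
The measure $\nu_i$ has at most four virtual masses, and at most two if $m_i<6$. So it has at most $m_i-1$ of them. By Vandermonde's determinant, (E1) expresses them as linear forms in $(\lambda_j)_{j\in Q_i}$ which do not depend on $\eps$. This gives the bound.

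Summing (E2) over a node shows that $f$ is an average, with positive weights, of the $h_i$ of the adjacent blocks. Conversely, $\eps^2f\le Ch_i$ at every port. So positivity spreads from one block to its whole component of $\Gamma$, and (E3) makes all $h_i$ and $f$ positive.

We have seen that $\lambda$ determines the $f$'s and the $g$'s of type (P2). The other $g$'s follow from (E2) along the zigzags. We can thus eliminate all these variables. Suppose that there are $E$ strands, $F$ nodes, and $G$ ports with two ends. Then $\Gamma$ has $2E-G$ edges and $n+F-2E+G$ components. The number of remaining equations is
\[
\sum_i(m_i-1)+E+(n+F-2E+G)-F-G=\sum_i m_i-E=\ell(\rho).
\]

The set $P_\eps$ is bounded by (E3). To find a point, prescribe $h_i=f=1$ and $g=0$, so that (E2) and (E3) hold. Then (E1) asks for a vector of size $O(\eps^2)$ to be a convex combination of the vectors $\pm(1,\tau,\dots,\tau^{m_i-2})$ given by the positions of $Q_i$. As $Q_i$ contains an alternating word of length $m_i$, the origin is interior to their convex hull.
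\end{proof}

\subsection{The realization}

The following statement implies Theorem~\ref{thm:positive}.

\begin{theorem}
For small $\eps>0$, the polar of $P_\eps$ realizes $\SC(Q)$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:basic}(3) and~\ref{lem:count}, it suffices to show that, for small $\eps$, every support contains a reduced word for $\rho$. Call an end of a strand \emph{saturated} if $L\ge f$. By (E2), each strand has a saturated end. If the statement fails, there are points of $P_\eps$, for a sequence $\eps\to0$, with the same saturated ends and the same support $X_1\cdots X_n$, which contains no reduced word for $\rho$. By Proposition~\ref{prop:glue}, we reach a contradiction if each $y_iX_iy_i'$ contains a reduced word for $w_{J_i}$ which uses no saturated end.

For a singleton, this follows from $h_i>0$. For a pair, we may assume that the bounded measures $\nu_i/h_i$ converge. The limit is nonzero and satisfies (E1), so it has $m_i$ atoms of alternating signs. Reading signs as letters through $\sigma$, they spell a reduced word for $w_{J_i}$, whose letters in $(0,1)$ belong to $X_i$. We check the virtual atoms port by port.

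In (P1), if the end is saturated, then $f\le h_i$ and the virtual mass vanishes in the limit. Otherwise it can only contribute the letter $p$, which is allowed.

In (P2), if no end is saturated, the two points contribute a subword of $qp$ on the left, or of $pq$ on the right, as allowed. If some end is saturated, then $f\le(1+C/\eps)h_i$ and the outer mass vanishes in the limit. If the short end is saturated, then $g\ge-\eps h_i$, so the inner point cannot contribute $p$. If the long end is saturated, then $g\le\eps h_i$, so it cannot contribute $q$. The possible contribution is thus the label of an unsaturated end.

In (P3) we have $m_i=3$. Call a word \emph{full} if it contains $pqp$ or $qpq$. If $p'=p$, the analysis of (P2) applies, with the right end in the role of the long end. It suffices to note that $qX_i$ is full if and only if $X_ip$ is, and that $qpX_i$ is full if and only if $pX_ip$ is. If $p'=q$, the limit shows that $pX_i$ is full, or equivalently that $X_iq$ is full. This is enough unless both ends are saturated. In that case $f\le h_i$, the virtual mass vanishes, and $X_i$ itself is full.
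\end{proof}

\section{Gale vectors of long words}\label{sec:indices}

In Sections~\ref{sec:indices} and~\ref{sec:obstructions}, $S=\{a,b,c\}$ with $m_{ab}\in\{3,4,5\}$, $m_{bc}=3$ and $m_{ac}=2$. The longest element $w_\circ$ has length $N\in\{6,9,15\}$, and we set $d=N-1$. We assume for a contradiction that Theorem~\ref{thm:negative} fails. By Lemma~\ref{lem:basic}(1), $\SC((abc)^k)$ is then polytopal for all large $k$.

Perturb the vertices of a realization into general position and take a Gale transform~\cite[Lecture~6]{Ziegler}. We obtain vectors $v_s(t)\in\R^d$, for $s\in S$ and \emph{times} $t\in[k]$, any $d$ of which are independent. Moreover, for each reduced word $s_1\cdots s_N$ for $w_\circ$ and all $t_1<\dots<t_N$,
\begin{equation}\label{eq:gale}
\sum_{i=1}^N\lambda_iv_{s_i}(t_i)=0,\qquad\text{where}\quad\lambda_i=\big|\det\big(v_{s_j}(t_j)\big)_{j\ne i}\big|>0 .
\end{equation}

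\subsection{Dominant terms}

We first pass to a limit in which each determinant has one dominant term. Part (1) below is a form of A.~P\'or's universality theorem for vector sequences~\cite{Por}; see also~\cite{BM}. We include a proof.

\begin{lemma}\label{lem:ramsey}
There is a sequence of configurations as above, the $n$-th with set of times $[n]$, together with bases $(E_{s,k})_{k\in[d]}$ of $\R^d$ for $s\in S$, such that the following holds for fixed times as $n\to\infty$.
\begin{enumerate}[(1)]
\item We have $v_s(t)=\sum_kx_{s,k}(t)E_{s,k}$ with $x_{s,k}(t)>0$, and for $k<k'$ and $t<t'$,
\[
\frac{x_{s,k'}(t)}{x_{s,k}(t)}=o\left(\frac{x_{s,k'}(t')}{x_{s,k}(t')}\right).
\]
\item For each word $s_1\cdots s_d$ and all $t_1<\dots<t_d$, all terms but one of
\[
\det\big(v_{s_p}(t_p)\big)_p=\sum_{\kappa\in[d]^d}\det\big(E_{s_p,\kappa_p}\big)_p\prod_px_{s_p,\kappa_p}(t_p)
\]
are negligible compared with the remaining one. This dominant $\kappa$ depends only on the word.
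\end{enumerate}
\end{lemma}

\begin{proof}
We use finitely many real functions of increasing tuples of times: the determinants, cross-ratios and ratios of terms appearing below, set to $0$ where undefined. By Ramsey's theorem, a large enough configuration has $n+2d-2$ times on which each function has constant sign and its arctangent varies by less than $1/n$. Rename these times
\[
p_1<\dots<p_{d-1}<1<\dots<n<q_1<\dots<q_{d-1}.
\]
After passing to a subsequence, each function has a limit in $[-\infty,\infty]$ which does not depend on the tuple.

Fix $s$, drop it from the notation, and orient $\R^d$ so that the determinants of $v$ at increasing times are positive. Set
\[
x_k(t)=\det\big(v(p_1),\dots,v(p_{k-1}),v(t),v(q_k),\dots,v(q_{d-1})\big)>0 .
\]
Fix $k<d$, and project along the $v(p_i)$ with $i<k$ and the $v(q_i)$ with $i>k$. On the resulting projective line, $\theta=x_{k+1}/x_k$ is a coordinate which increases with time from $\theta(p_k)=0$ to $\theta(q_k)=\infty$. Let $u\in[0,1]$ be the common limit of the cross-ratios
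\[
\frac{(\theta_2-\theta_1)(\theta_4-\theta_3)}{(\theta_3-\theta_1)(\theta_4-\theta_2)}
\]
of four increasing times. The quadruples $(p_k,t,t',q_k)$ give $\theta(t)/\theta(t')\to u$ for all $t<t'$, hence $u^2=u$. The cross-ratios of $(p_k,1,2,3)$ and $(1,2,3,q_k)$ have sum less than $1$, hence $u\le1/2$. So $u=0$, which is the estimate in (1). It makes the diagonal term of $\det(x_k(t))_{k,t\in[d]}$ dominant. Thus the linear forms defining the $x_k$ are independent, and we take $(E_k)$ to be their dual basis.

For (2), we may assume that each coefficient $\det(E_{s_p,\kappa_p})_p$ vanishes for all $n$ or for none. The ratio of two nonzero terms is a function of the increasing tuple formed by the $p_i$, $t_i$ and $q_i$, so its limit does not depend on the $t_i$. Changing a time at which the two terms differ multiplies the ratio by a factor tending to $0$ or $\infty$. Its limit is therefore zero or infinite.
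\end{proof}

We call $\kappa_p$ the \emph{index} of the $p$-th letter of $s_1\cdots s_d$.

\subsection{Separation}

Let $R=s_1\cdots s_N$ be a reduced word for $w_\circ$. For $i\ne j$, let $\kappa(i,j)$ be the index that the $i$-th letter of $R$ has once the $j$-th letter is deleted. These numbers are the \emph{indices of $i$}. We say that $i$ \emph{separates} $j$ from $j'$ if $\kappa(i,j)\ne\kappa(i,j')$.

Choose times and set $u_i=\lambda_iv_{s_i}(t_i)$ and $u_i^k=\lambda_ix_{s_i,k}(t_i)E_{s_i,k}$. By~\eqref{eq:gale}, we can identify $\R^d$ with $\R^N/\R(1,\dots,1)$ by sending $u_i$ to $e_i$. In the basis $(u_h)_{h\ne j}$, the coefficient of $u_i$ in a vector $y$ is $y_i-y_j$. For $y=u_i^k$, Cramer's rule and Lemma~\ref{lem:ramsey}(2) show that it tends to $1$ if $k=\kappa(i,j)$, and to $0$ otherwise. Therefore
\begin{equation}\label{eq:limit}
u_i^k\longrightarrow-\sum_{j\ne i,\ \kappa(i,j)=k}e_j .
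\end{equation}
This limit is nonzero exactly when $k$ is an index of $i$.

\begin{lemma}\label{lem:sep}
\begin{enumerate}[(1)]
\item If $i<i'$ and $s_i=s_{i'}$, then each index of $i$ is smaller than each index of $i'$.
\item If $i$ separates $i'$ from $j$, then $\kappa(i',i)=\kappa(i',j)$.
\item If $i<i'$ and $s_i=s_{i'}$, then some $h$ with $i<h<i'$ separates $i$ from $i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k$ and $k'$ be indices of $i$ and $i'$. Write $u_{i'}^k=\mu u_i^k$ and $u_i^{k'}=\mu'u_{i'}^{k'}$. By~\eqref{eq:limit}, the positive numbers $\mu,\mu'$ are bounded. If $k>k'$, Lemma~\ref{lem:ramsey}(1) gives $\mu\mu'\to\infty$, a contradiction. If $k=k'$, the limits of $u_i^k$ and $u_{i'}^k$ are positively proportional, so the sums in~\eqref{eq:limit} run over the same set. For $j$ in this set, $\kappa(i,j)=\kappa(i',j)$. The dominant term would then have a repeated column.

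(2) Let $k=\kappa(i,i')$ and $k'=\kappa(i',i)$, and suppose that $k'\ne\kappa(i',j)$. In the basis $(u_h)_{h\ne j}$, the coefficients of $(u_i,u_{i'})$ tend to $(0,-1)$ for $u_i^k$ and to $(-1,0)$ for $u_{i'}^{k'}$. Substituting these two vectors for $u_i,u_{i'}$ thus multiplies the determinant by a factor tending to $-1$. But the new determinant is a sum of negligible terms.

(3) Let $k=\kappa(i,i')$ and $k'=\kappa(i',i)$, and set $x_l=x_{s_i,l}$. The dominant terms give
\[
\lambda_{i'}/\lambda_i\sim A\,x_k(t_i)/x_{k'}(t_{i'}),
\]
where $A$ depends only on $n$ and on the times of the positions separating $i$ from $i'$. By (1) and~\eqref{eq:limit}, both $u_{i'}^k$ and $u_i^{k'}$ tend to $0$. Comparing them with $u_i^k$ and $u_{i'}^{k'}$ gives
\[
A\,x_k(t_{i'})/x_{k'}(t_{i'})\to0\qquad\text{and}\qquad A\,x_k(t_i)/x_{k'}(t_i)\to\infty .
\]
If no position between $i$ and $i'$ separates them, we can shift $t_i,\dots,t_{i'}$ without changing $A$. With the other times far enough away, the same time can serve once as $t_i$ and once as $t_{i'}$. The two limits then contradict each other.
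\end{proof}

Formula~\eqref{eq:limit} and Lemma~\ref{lem:sep} are preserved when we reverse all words and replace each index $k$ by $N-k$. We refer to this as \emph{mirror symmetry}.

\section{The three obstructions}\label{sec:obstructions}

We now prove Theorem~\ref{thm:negative}. In each type, long chains of inequalities from Lemma~\ref{lem:sep}(1) determine some indices of the letter $b$. These force $a$ and $c$ to have the same sign in a situation where~\eqref{eq:gale} requires opposite signs.

\subsection{Types $B_3$ and $H_3$}

Set $X=cbabc$, and
\[
\begin{array}{lll}
U=babcbab, & Y=aba & \text{in type } B_3,\\
U=babcbababcbab,\quad & Y=ababcbaba\quad & \text{in type } H_3.
\end{array}
\]
The palindrome $U$ is the reflection in $\sqrt2\alpha_a+2\alpha_b+\alpha_c$, respectively in $\phi^2\alpha_a+2\phi\alpha_b+\phi\alpha_c$, where $\phi$ is the golden ratio. This root is orthogonal to $\alpha_a$ and $\alpha_c$. So $acU$ and $caU$ are reduced words for $w_\circ=-1$, and so are their cyclic rotations, among which are $cUa=XbY$ and $aUc=YbX$. The generator $b$ commutes with $X$ by the braid relations, hence also with $Y$.

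Call a position $p$ of a reduced word $R$ for $w_\circ$ \emph{high} if it carries $b$ and has an index at least $p$. An initial $b$ is high. Suppose that $p$ is high and that $p+2$ carries $b$. Let $R'$ be a reduced word for $w_\circ$ obtained by moving one letter from the left of position $p+2$ to its right. Then $p+1$ is high in $R'$. Indeed, all indices of $p+2$ in $R$ are at least $p+1$, and $R$ and $R'$ agree once the moved letter is deleted.

\begin{lemma}\label{lem:high}
The positions $5$, $N-6$ and $N-2$ of $acU$ are high.
\end{lemma}

\begin{proof}
We iterate the rule above and underline the high position. The arrow $\to$ moves the first letter to the end, and $\to^j$ does so $j$ times. The arrow $\Rightarrow$ replaces a factor $bX$ by $Xb$, or $bY$ by $Yb$. In type $B_3$:
\begin{align*}
&\ub abcbabca\to a\ub cbabcab\Rightarrow ac\ub abcbab,\\
&\ub abacbabc\Rightarrow a\ub abcbabc\to ba\ub cbabca\Rightarrow bac\ub abcba\to acba\ub cbab,\\
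&\ub cbabacba\to c\ub abacbab\Rightarrow ca\ub abcbab\to^2 babc\ub abca\\
&\qquad\Rightarrow bacba\ub cba\to acbabc\ub ab .
\end{align*}
In type $H_3$:
\begin{align*}
&\ub ababcbabcababc\to^2 ba\ub cbabcababcba\Rightarrow bac\ub abcbababcba\\
&\qquad\to acba\ub cbababcbab,\\
&\ub abcbababcbabca\to^4 baba\ub cbabcababc\Rightarrow babac\ub abcbababc\\
&\qquad\to^3 acbabcba\ub abcbab,\\
&\ub cbababcbabacba\to c\ub ababcbabacbab\Rightarrow ca\ub abcbababcbab\\
&\qquad\to^4 bcbaba\ub cbabcaba\Rightarrow bcbabac\ub abcbaba\to^5 acbabcbababc\ub ab .\qedhere
\end{align*}
\end{proof}

Let $x\in\{a,c\}$. By Lemmas~\ref{lem:high} and~\ref{lem:sep}(1), the $q$-th letter of $U$ has index at least $q+1$ in $xU$, for $q\in\{5,N-6,N-2\}$. By mirror symmetry, it has index at most $q$ in $Ux$, for $q\in\{N-6,5,1\}$.

Consider $R=xUx'$ with $\{x,x'\}=\{a,c\}$. This word is $XbY$ or $YbX$. Let $r\in\{6,N-5\}$ be the position of the displayed $b$. The bounds above give
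\[
\kappa(2,1)=1\qquad\text{and}\qquad\kappa(r,1)<\kappa(r,N).
\]
Deleting $r$ from $R$ gives the same word as deleting the first letter of the reduced word $bXY$ or $bYX$. Lemma~\ref{lem:sep}(1), applied to the latter, gives $\kappa(2,r)\ge2$. So $2$ separates $r$ from $1$, and Lemma~\ref{lem:sep}(2) yields $\kappa(r,2)=\kappa(r,1)$. Then $r$ separates $2$ from $N$, and the same lemma yields $\kappa(2,N)=\kappa(2,r)\ge2$.

Place $U$ at the times $3,\dots,N$, and let $\varphi$ be a nonzero linear form vanishing on its $d-1$ vectors. In the coordinates attached to $R$, it is proportional to $y_1-y_N$. As $\kappa(2,1)=1\ne\kappa(2,N)$, formula~\eqref{eq:limit} gives $\varphi(u_2^1)/\varphi(u_1)\to-1$. So for $t\in\{1,2\}$ and large $n$, the sign of $\varphi(v_x(t))$ is opposite to that of $\varphi(E_{b,1})$. In particular, $\varphi(v_a(1))$ and $\varphi(v_c(2))$ have the same sign. This contradicts~\eqref{eq:gale} for $acU$.

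\subsection{Type $A_3$}

The four factors of length six of the periodic word $(babc)^\infty$ are reduced words for $w_\circ$. They are the words $bxbybx$ with $\{x,y\}=\{a,c\}$ and their reverses.

In a factor of length five, a letter $b$ at position $p$ has index $p$. Indeed, for $p\ge2$, extend the factor by one letter on the left. The new word has $b$ at positions $p-1$ and $p+1$, so induction and Lemma~\ref{lem:sep}(1) give the lower bound $p$. Mirror symmetry gives the upper bound.

Let $R=bxbybx$. We have just seen that
\[
\kappa(3,1)=2,\quad\kappa(3,6)=3,\quad\kappa(5,1)=4,\quad\kappa(5,6)=5 .
\]
So the sets of indices of the positions $1$, $3$, $5$ are $\{1\}$, $\{2,3\}$, $\{4,5\}$. By Lemma~\ref{lem:sep}(3), $2$ separates $1$ from $3$, and $4$ separates $3$ from $5$. Lemma~\ref{lem:sep}(2) then gives
\[
\kappa(3,2)=2,\quad\kappa(3,4)=\kappa(3,5),\quad\kappa(5,4)=\kappa(5,3).
\]
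The same lemma determines the remaining indices.
\begin{itemize}
\item If $\kappa(3,5)=3$, then $3$ separates $5$ from both $1$ and $2$. Hence $\kappa(5,2)=\kappa(5,3)=\kappa(5,1)=4$.
\item If $\kappa(3,5)=2$, then $3$ separates $5$ from $6$, so $\kappa(5,3)=5$. Thus $5$ separates $1$ from both $3$ and $4$, and neither $3$ nor $4$ separates $1$ from $5$. Position $2$ must do so, and $\kappa(5,2)=4$.
\end{itemize}
The two outcomes are described by the labeled paths
\[
1\overset{1}{-}2\overset{2}{-}3\overset{3}{-}4\overset{4}{-}5\overset{5}{-}6
\qquad\text{and}\qquad
1\overset{1}{-}2\overset{4}{-}5\overset{5}{-}4\overset{2}{-}3\overset{3}{-}6 ,
\]
where $\kappa(i,j)$, for $i\in\{1,3,5\}$, is the label of the edge leaving $i$ towards $j$.

Let $e_k'$ be the limit~\eqref{eq:limit} of $u_i^k$, where $i$ is the odd end of the edge labeled $k$. The sum of the $e_k'$ over the edges at $j$ is $e_j$ if $s_j=b$, and $-e_j$ otherwise. So the $e_k'$ form a basis. Consequently, after positive rescaling of rows and columns, the matrix of the vectors of $R$ in the basis $(E_{b,k})$ tends to the incidence matrix of the path, with sign $+$ in the columns of $b$ and $-$ in the others. Each maximal minor of this matrix therefore has a dominant term in its expansion over permutations. This term matches each remaining vertex with its edge towards the deleted one, and rescaling does not affect its dominance.

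Consider the minor of the word $xbybx$. Its dominant term matches the middle letter with row $3$ for the first path, and with row $5$ for the second. The same word also arises from the reverse of $R$, for which mirror symmetry gives row $3$ or row $1$. Hence the row is $3$, and all four words have the first path.

We now read off these four bidiagonal limits, using times at least $6$ and large $n$. Both $a$ and $c$ occur at every position in one of the four words. So all coordinates of $v_a(t)$ and $v_c(t)$ in the basis $(E_{b,k})$ are negative. Let $\theta_k$ denote the ratio of coordinate $k+1$ to coordinate $k$. Each of $ab$, $ba$, $bc$, $cb$ occurs at positions $(k,k+1)$ in one of the four words. So
\[
\theta_k(v_s(t))=o\big(\theta_k(v_{s'}(t'))\big)
\]
if $t<t'$ and exactly one of $s,s'$ is $b$. By transitivity, this holds for all $s,s'$ if $t'\ge t+2$.

For times spaced in this way, the determinant of any word of length five is dominated by its diagonal term. Its sign then depends only on the number of letters $b$. In particular, deleting the first or the second letter of the reduced word $acbacb$ gives determinants of the same sign. By Cramer's rule, this contradicts~\eqref{eq:gale}, and Theorem~\ref{thm:negative} is proved. \qed

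\section{The classification and remaining questions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Sufficiency in both parts is Theorem~\ref{thm:positive}. Necessity in (1) is Theorem~\ref{thm:negative}, since a word in a standard parabolic subgroup has the same subword complex in $W$. For (2), suppose that $\rho=uw_Jv$, where the lengths add and $J=\{a,b,c\}$ is of type $A_3$. For large $k$, the word $u(abc)^kv$ has Demazure product $\rho$. Its subword complex is not polytopal by Lemma~\ref{lem:basic}(2) and Theorem~\ref{thm:negative}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:perm}]
A factor $w_J$ of type $A_3$ makes four entries pairwise inverted, so it gives a pattern $4321$. Conversely, B.~Tenner~\cite{Tenner} proved that a permutation containing a $2143$-avoiding pattern $\pi$ has a reduced word in which a shifted reduced word for $\pi$ is a factor. Apply this to $\pi=4321$.
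\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:multi}]
The multi-cluster complex is $\SC(\mathrm{c}^k\mathrm{w})$, where $\mathrm{c}$ is a word for a Coxeter element and $\mathrm{w}$ is a particular reduced word for $w_\circ$~\cite{CLS}. In rank at most two, apply Theorem~\ref{thm:positive}. Otherwise choose a connected set $J$ of three generators, and a word $Q_J$ on $J$ given by Theorem~\ref{thm:negative}. For $k\ge|Q_J|$, the word $\mathrm{c}^k$ contains $Q_J$, and $\mathrm{w}$ contains a reduced word for $w_Jw_\circ$. We conclude by Lemma~\ref{lem:basic}(1) and (2).
\end{proof}

Our results concern all words with a given group or Demazure product, and do not characterize the individual polytopal words. For example, the root independent words for $w_\circ$ in type $A_3$ are polytopal by~\cite{PS} but are not covered by Theorem~\ref{thm:positive}. We also give no explicit value for $k_0$, which comes from Ramsey's theorem and a limit argument. Finally, we leave open whether the hypothesis on $W$ can be removed from Theorem~\ref{thm:main}(2).

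\begin{question}
Let $\rho$ be an element of any Coxeter group, no reduced word of which has a factor $w_J$ with $J$ of type $A_3$, $B_3$ or $H_3$. Is $\SC(Q)$ polytopal whenever $\delta(Q)=\rho$?
\end{question}

The condition on $\rho$ is necessary by Theorem~\ref{thm:negative} and Lemma~\ref{lem:basic}(2).

\end{document}
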